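\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem*{maintheo}{Main Theorem}
\newtheorem*{theoA}{Theorem A}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{ques}[theo]{Question}
\numberwithin{equation}{section}

\newcommand{\partn}[1]{\smallskip\noindent\textbf{#1.}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\hd}{\widehat d}
\newcommand{\eps}{\varepsilon}

\title{A Cantor attractor with two ergodic measures\\ and no physical measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A solenoidal attractor of a smooth interval map carries a single invariant probability measure, which describes the statistics of every orbit in its basin.
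We show that this fails for general Cantor attractors.
For every sufficiently large even integer~$\ell$ there are real polynomials with two critical points, both of order~$\ell$, having a minimal Cantor set that attracts Lebesgue almost every bounded real orbit and carries exactly two ergodic measures.
The empirical measures of almost every such orbit accumulate on the whole segment joining these two measures.
In particular, these polynomials have no physical measure.
\end{abstract}

\section{Introduction}

Lebesgue almost every orbit of a smooth interval map with non-flat critical points is attracted by a periodic orbit, by a cycle of intervals, or by a minimal Cantor set~\cite{BL91,vSV04}.
An attractor of the first kind always carries a physical measure, and Hofbauer and Keller showed that one of the second kind need not~\cite{HK90}.
This paper treats the third kind.
We show that a Cantor attractor of a real polynomial can have more than one invariant probability measure, and can fail to have a physical measure.

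Given an even integer $\ell\ge2$ and $a>0$, consider the odd polynomial
$$ f_a(z)=a\int_0^z(s^2-1)^{\ell-1}\,ds . $$
Its only critical points are $1$ and $-1$, and both are turning points of order~$\ell$.
It has a unique fixed point $\beta(a)$ in $(1,+\infty)$, and there is a unique $a_*>0$ such that $f_{a_*}(1)=-\beta(a_*)$.
For $a\in(0,a_*]$ the interval $I_a=[-\beta(a),\beta(a)]$ is mapped into itself, and all other real orbits are unbounded.

Recall that the \emph{empirical measures} of a point $z$ under a map $f$ are the measures $\frac1k\sum_{j<k}\delta_{f^j(z)}$.
A measure is \emph{physical} if it is the weak$^*$ limit of the empirical measures of each point in a set of positive Lebesgue measure.

\begin{maintheo}
For every sufficiently large even integer $\ell$ there are uncountably many $a\in(0,a_*)$ for which $f_a$ has the following properties.
\begin{enumerate}
\item[1.] Both critical points have the same $\omega$-limit set $X$. It is a Cantor set on which $f_a$ is minimal.
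\item[2.] The invariant probability measures supported on $X$ form a segment, whose end points are two distinct ergodic measures $\mu_+$ and $\mu_-$.
\item[3.] For Lebesgue almost every $z\in I_a$ we have $\omega(z)=X$, and the set of accumulation points of the empirical measures of $z$ is this whole segment.
\end{enumerate}
\end{maintheo}

The two ergodic measures give different masses to the positive half-line (Proposition~\ref{p:measures}), so we obtain the following.

\begin{coro}
For the parameters given by the Main Theorem, $f_a$ has no physical measure.
Moreover, for Lebesgue almost every $z\in I_a$ the proportion of positive numbers among $z,f_a(z),\dots,f_a^{k-1}(z)$ has no limit as $k\to+\infty$.
\end{coro}

A Cantor attractor is either \emph{solenoidal}, that is, produced by infinitely many renormalizations, or \emph{wild}.
Solenoidal attractors are uniquely ergodic~\cite[Chapter~V]{dMvS93}, so $X$ is wild.
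The first wild attractors were found by Bruin, Keller, Nowicki and van Strien~\cite{BKNS96}, answering a question of Milnor~\cite{Mil85}.
They have Fibonacci combinatorics and are uniquely ergodic, see~\cite{LM93}.
Further unimodal examples are in~\cite{BKS97,Bru98} and in the recent work of Alvin and \v Cin\v c~\cite{AC26}, and Ji has recently obtained one for a symmetric bimodal Fibonacci map~\cite{Ji26}.
To our knowledge, no Cantor attractor of a smooth interval map was known to carry two invariant measures, or to lack a physical measure.

Without the requirement of attraction much more is possible.
Bruin gave a logistic map whose post-critical set is minimal but not uniquely ergodic~\cite{Bru03}, and Cortez and Rivera-Letelier realized every non-empty metrizable Choquet simplex in this way~\cite{CR10}.
However, logistic maps have no wild attractors~\cite{Lyu94}, so those sets with more than one invariant measure attract only a set of measure zero.
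Martens and Winckler constructed infinitely renormalizable Lorenz maps with no physical measure~\cite{MW18}.
There the discontinuity provides trapping regions at all scales.
For a smooth map such regions force the attractor to be a solenoid, so the trapping regions of our examples have to leak.

Our construction gives two ergodic measures, and it needs a large critical order that we have not tried to estimate.
It leaves the following questions open.

\begin{ques}
Which Choquet simplices occur as the space of invariant probability measures on a Cantor attractor of a real polynomial?
\end{ques}

\begin{ques}
Is there such an attractor, without a physical measure, for a polynomial all of whose critical points are quadratic?
\end{ques}

\subsection{Notes and references}

The invariant measures are controlled by the idea of~\cite{CR10}, which builds on~\cite{BKS97,Bru03}.
One records how the orbit blocks of each level are assembled from those of the previous level.
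Very long repetitions make the resulting stochastic matrices summably close to prescribed ones, and summable errors do not change the inverse limit.
Here the prescribed matrix is the $2\times2$ identity.

Producing two ergodic measures by a two-point extension goes back to ideas of Furstenberg~\cite{Fur61} and Veech~\cite{Vee69}.
In our case the extension is provided by the symmetry $z\mapsto-z$.
Almost restrictive intervals were introduced by Johnson~\cite{Joh87}, and almost parabolic cycles were used to control empirical measures in~\cite{HK90}.
The view of a wild attractor as a transient random walk among scales is from~\cite{BKNS96}.
Li and Shen~\cite{LS16} bounded the topological complexity of unimodal Cantor attractors by pulling back the set of escaping points, and we estimate a set of the same kind.

We do not use any earlier existence theorem for wild attractors.
The only results we quote are the standard ones listed in~\S\ref{ss:facts} and elementary facts about minimal sets.

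\subsection{Strategy and organization}

We construct three sequences of return maps near the critical point $1$, related by
$$ u_n=u_{n-1}\circ g_n^{T_n+1},\qquad h_n=u_{n-1}\circ u_n,\qquad g_{n+1}=g_n\circ h_n^{S_n}. $$
The map $g_n$ has an almost restrictive interval, which orbits can leave only through a small central gap.
Since $\ell$ is large, nearly all of that gap lies in the almost restrictive interval of $g_{n+1}$.
This makes $X$ an attractor.
The map $u_n$ carries orbits from one critical point to the other, which makes $X$ minimal.
The map $h_n$ is close to a saddle-node bifurcation.
The number $S_n$ can therefore be arbitrarily large with no loss in the geometry, and this keeps the statistics of the two critical orbits apart.

After some preliminaries in~\S\ref{s:prel}, in~\S\ref{s:reduced} we describe the combinatorics and deduce the Main Theorem from a statement about a single map, Theorem~A.
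In~\S\ref{s:bounds} we prove geometric bounds that are independent of $S_n$.
The invariant measures on $X$ are determined in~\S\ref{s:measures}.
In~\S\ref{s:typical} we estimate the measure of the set of points that move away from $X$, and complete the proof of Theorem~A.

\section{Preliminaries}\label{s:prel}

We write $f=f_a$, $c=1$ and $L=\log\ell$.
The letter $C$ denotes an absolute constant that may change from line to line.
In particular, it does not depend on $\ell$, on $a$, or on the level of the construction.
We assume that $\ell$ is large compared with these constants.
The image of a set or of a measure under $z\mapsto-z$ is indicated by a star.

The \emph{distortion} of a diffeomorphism $\psi$ is $\sup|\psi'|/\inf|\psi'|$.
An interval $I'$ is \emph{$\tau$-well inside} an interval $I\supset I'$ if both components of $I\setminus I'$ have length at least $\tau|I'|$.
The \emph{hyperbolic measure} of $(\alpha,\alpha')$ is $\bigl(\frac1{x-\alpha}+\frac1{\alpha'-x}\bigr)dx$.

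\subsection{Standard facts}\label{ss:facts}

All the roots of $f'$ are real, so $f$ has negative Schwarzian derivative.
The fixed points $\pm\beta(a)$ are repelling.
We can therefore use the following results, see~\cite[Chapters~II--IV]{dMvS93}.

\begin{itemize}
\item \emph{Koebe principle.}
Suppose that $f^k$ maps an open interval $V$ diffeomorphically onto $I$.
Then it does not decrease hyperbolic measure.
If $I'$ is $\tau$-well inside $I$, then the preimage of $I'$ is $\tau^2/(1+2\tau)$-well inside $V$, and the distortion of $f^k$ on it is at most $(1+1/\tau)^2$.

\item \emph{Singer's theorem.}
Each non-repelling cycle of $f$ in $I_a$ has an immediate basin that contains a critical point.

\item \emph{Ma\~n\'e's theorem.}
A compact forward invariant subset of $I_a$ containing no critical point and no non-repelling cycle has Lebesgue measure zero.

\item \emph{Absence of wandering intervals.}
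Suppose that all cycles of $f$ in $I_a$ are repelling.
Then the lengths of the intervals of monotonicity of $f^k|_{I_a}$ tend to $0$ with $k$.
Moreover, the lengths of the components of $f^{-k}(I)$ in $I_a$ tend to $0$ with $|I|$, uniformly in $k$.

\item \emph{Nice sets.}
Suppose that an open set contains both critical points and is disjoint from the forward orbit of its boundary.
Then its first entry map sends each component of its domain diffeomorphically onto a component of the set.
\end{itemize}

\subsection{Branches}

Near $c$ we have $f_a(z)=f_a(c)+a\,\xi(z)^\ell$, where $\xi$ is a diffeomorphism independent of $a$ with $\xi(c)=0$.
We restrict $\xi$ to an interval compactly contained in $(0,\beta(a_*))$ on which its distortion is at most $1.01$, and use $x=\xi(z)$ as a coordinate.
In this chart $c$ is the origin.
For a set $A$ in the chart, $-A$ is its reflection in the chart, so that $f(-A)=f(A)$, whereas $A^*$ lies near the other critical point.

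In the chart, the Koebe principle takes the following form.
The hyperbolic measure of a set is at most twice that of its image.
The distortion on the preimage of $I'$ is at most $C(1+1/\tau)^2$.
If $\tau\ge14$, this distortion is at most $2$ and the preimage is $1$-well inside $V$.

A \emph{branch} of \emph{time} $t\ge1$ and \emph{parity} $\sigma\in\{1,-1\}$ is a map of the form
$$ \varphi=\pm\,\xi\circ(\sigma f^t)\circ\xi^{-1}. $$
We write $t(\varphi)=t$.
Branches are even functions, so the outer sign does not affect further compositions.
Since $f$ is odd, a composition of branches is a branch; times add and parities multiply.

The branch $\varphi$ is \emph{folding onto} $J=[-p,p]$ if the map
$$ H(s)=\pm\,\xi\bigl(\sigma f^{t-1}(f(c)+as)\bigr) $$
is a diffeomorphism from a compact interval $V\ni0$ onto $J$.
Then $\varphi(x)=H(x^\ell)$ on the \emph{domain} $D(\varphi)=\{x\mid x^\ell\in V\}$.
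We always choose the outer sign so that $H$ is increasing, and hence $\varphi$ has a minimum at $0$.

On the positive half of the chart we use the measure
$$ m=\ell\,\frac{dx}{x}. $$

\begin{lemm}\label{l:fold}
Let $\varphi$ be folding onto $[-p,p]$, put $U=[-p/30,p/30]$, and suppose $\varphi(0)\in U$.
Then for all $x,x'>0$ in $\varphi^{-1}(U)$ and every measurable set $A$ of such points, each of the following numbers belongs to $[\frac12,2]$:
\begin{gather}
\frac{\varphi(x)-\varphi(0)}{\varphi(x')-\varphi(0)}\Bigl(\frac{x'}{x}\Bigr)^{\ell},\label{e:value}\\
\frac{x\,\varphi'(x)}{\ell\,(\varphi(x)-\varphi(0))},\qquad
\frac{\varphi'(x)}{\varphi'(x')}\Bigl(\frac{x'}{x}\Bigr)^{\ell-1},\label{e:der}\\
\frac1{m(A)}\int_{\varphi(A)}\frac{dw}{w-\varphi(0)}\quad(\text{if } m(A)>0).\label{e:log}
\end{gather}
\end{lemm}

\begin{proof}
The interval $U$ is $14$-well inside $[-p,p]$, so $H$ has distortion at most $2$ on $H^{-1}(U)$.
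This gives~\eqref{e:value} and~\eqref{e:der}, and~\eqref{e:log} is obtained by integrating the first expression in~\eqref{e:der}.
\end{proof}

The same proof applies, with $K$ in place of $2$, to any map $H(x^\ell)$ with $H$ increasing and of distortion at most $K$.

\section{Reduced statement}\label{s:reduced}

We define one step of the construction in~\S\ref{ss:comb}.
In~\S\ref{ss:main} we state Theorem~A and derive the Main Theorem from it.

\subsection{Configurations and their renormalization}\label{ss:comb}

\begin{defi}
A \emph{configuration} for $f$ is a quadruple $(p,q,u,g^+)$ such that:
\begin{itemize}
\item $0<q\le p/200$, and $J=[-p,p]$ is contained in the chart;
\item $u$ is a branch of parity $-1$ that maps an interval $\hd\subset(0,q)$ diffeomorphically onto $J$;
\item $g^+$ is a branch of parity $1$, folding onto $J$, such that $D(g^+)\cap\hd=\emptyset$ and $g^+(0)\in[-q,0]$.
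\end{itemize}
We put $G=[-q,q]$ and $U=[-p/30,p/30]$, and denote by $d$ the part of $\hd$ that $u$ maps onto $U$.
\end{defi}

The map $g^+$ has a positive fixed point $p^+$, because $g^+(x)<x$ for small $x>0$, while $g^+$ takes the value $p$ at the end of $D(g^+)\subset G$.
By~\eqref{e:der} the derivative at each positive fixed point is at least $\ell/2$.
So $p^+$ is unique, and $g^+(x)>x$ for $x>p^+$.
We say that the configuration has \emph{size at most} $\Lambda\ge0$ if
\begin{equation}\label{e:size}
|d|\ge\exp(-\Lambda)\,p\qquad\text{and}\qquad p^+\ge\exp(-\Lambda/4)\,q .
\end{equation}

Now let $(p^-,q^-,u^-,g)$ be a configuration, with associated intervals $J^-$, $U^-$, $\hd^-$ and $d^-$.
Let $p$ be the positive fixed point of $g$, and put $J=[-p,p]$ and $U=[-p/30,p/30]$.
Given integers $T\ge1$ and $S\ge3$, consider the following conditions.

\begin{itemize}
\item[(R1)]
Let $\hd^{(T)}\subset(p,q^-)$ be the $T$-th preimage of $\hd^-$ under $g|_{x\ge0}$.
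We require $g(0)\in-\hd^{(T)}$.

Then $g(0)<-p$, so there is $q\in(0,p)$ with $g(q)=-p$.
We call $J$ the \emph{trap} and $G=[-q,q]$ its \emph{gap}.
The branch $u=\pm u^-\circ g^{T+1}$ has parity $-1$, is folding onto $J^-$, and satisfies $D(u)\subset(-q,q)$.

\item[(R2)]
We require $u(0)\in-\hd^-$.

Then $h=\pm u^-\circ u$ has parity $1$, is folding onto $J^-$, and satisfies $D(h)\subset D(u)$.
Since $-\hd^-$ lies to the left of $J$, the branch $u$ maps an interval $\hd\subset(0,q)$, to the right of $D(h)$, diffeomorphically onto $J$.

\item[(R3)]
Put $B_0=[q,p]$.
As long as $h(0)\le\min B_j$, let $B_{j+1}$ be the preimage of $B_j$ under $h|_{x\ge0}$.
Since $B_1\subset(-q,q)$, each $B_{j+1}$ lies strictly to the left of $B_j$.
We require that $B_{S-1}$ be defined and contain $h(0)$.

Then $g^+=\pm g\circ h^S$ has parity $1$, is folding onto $J$, and satisfies $D(g^+)\subset D(h)$.
We also require $g^+(0)\in[-q,0]$.
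\end{itemize}

If these conditions hold, we call $(p,q,u,g^+)$ the \emph{renormalization of type} $(T,S)$ of the given configuration.
It is a configuration provided $q\le p/200$.
This is guaranteed by the next result, which we prove in~\S\ref{s:bounds}.

\begin{prop}\label{p:bounds}
There is an absolute constant $C_0$ such that the following holds for all large $\ell$.
Suppose that $(p^-,q^-,u^-,g)$ has size at most $\Lambda$, and let $T=\lceil\ell+\Lambda\rceil$.
\begin{enumerate}
\item[1.] If \textup{(R1)} holds, then $q\le2p/\ell$ and $\log(p/q)\le C(1+\Lambda/\ell)L$.
\item[2.] If \textup{(R1)--(R3)} hold for some $S\ge3$, then the renormalization is a configuration of size at most $C_0L+\Lambda/2$.
Moreover,
$$ m([p^+,q])\le C(\Lambda+L)\qquad\text{and}\qquad m(d)\ge p/(Cq^-). $$
\end{enumerate}
\end{prop}

Suppose that (R1) holds and $q\le p/200$.
The \emph{entry time} $\tau(z)$ of $z\in I_a$ is the least $k\ge0$ such that $f^k$ or $-f^k$ maps a compact interval containing $z$ diffeomorphically onto $U$, and sends $z$ into the interior of $G$.

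\begin{lemm}\label{l:entry}
The entry time is finite Lebesgue almost everywhere.
Furthermore, for each non-repelling cycle, a component of its immediate basin contains a critical point and is contained in $J\cup J^*$.
\end{lemm}

\begin{proof}
Put $t=t(g)$.
In the chart, $f^t$ equals $g$ or $-g$ on $J$.
So it has exactly two fixed points in $J$: an end point of $J$, with multiplier greater than $1$, and an interior point with negative multiplier.
All points of the orbit of the first one, and their images under $z\mapsto-z$, are fixed by $f^t$ with the same multiplier.
Hence none of them is in the interior of $J$.
Both end points of $J$ have the same image, so $\Int(J\cup J^*)$ is nice.

The boundary of this set is mapped into repelling cycles, so the second assertion follows from Singer's theorem.
In particular each non-repelling cycle meets $\Int(J\cup J^*)$.
By Ma\~n\'e's theorem almost every point enters this set, and it does so through a diffeomorphism onto one of its components.

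It remains to see that almost every point of $J$ enters $\Int G$ under iteration of $g$.
The map $g$ sends each of the intervals $\pm[q,p]$ diffeomorphically onto $J$.
Since $g(0)<-p$ and $g'(p)>1$, the two inverse maps extend to a neighborhood of $J$ and send it into itself.
By the Koebe principle, the distortion on $J$ of all their compositions is bounded by a constant depending on $g$.
So at each step a fixed proportion of the remaining points falls into $G$.
\end{proof}

\subsection{Proof of the Main Theorem}\label{ss:main}

\begin{theoA}
Let $\ell$ be large.
Suppose that $f$ has configurations $(p_n,q_n,u_n,g_{n+1})$, $n\ge0$, that the first one has size at most $\Lambda_0$, and that for $n\ge1$ the $n$-th is the renormalization of the previous one of type $(T_n,S_n)$, where
$$ T_n=\lceil\ell+\Lambda_{n-1}\rceil,\qquad\Lambda_n=C_0L+\Lambda_{n-1}/2 . $$
Denote by $\tau_n$ the entry time of level $n$, and assume that:
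\begin{enumerate}
\item[(i)] $t(g_1)\ge32\,t(u_0)$, and $f^j(c)<0$ for $1\le j<t(g_1)$;
\item[(ii)] for each $n\ge1$ we have $S_n\ge2^{n+5}$ and $\Leb\{\tau_n>S_n/n\}\le2^{-n}$.
\end{enumerate}
Then $f$ has properties 1--3 of the Main Theorem.
\end{theoA}

The Main Theorem follows from Theorem~A and the next lemma.

\begin{lemm}
For all large $\ell$, the hypotheses of Theorem~A hold for uncountably many $a\in(0,a_*)$.
\end{lemm}

\begin{proof}
A \emph{window} is a compact interval of parameters.
A continuous function $y(a)$ \emph{sweeps} a continuous family of compact intervals $I(a)$ on a window if $y(a)\in I(a)$ throughout, and $y(a)$ is the left end point of $I(a)$ at one end of the window and the right end point at the other.
In that case $y$ sweeps every continuous family of subintervals on some smaller window.
We construct nested windows on which the $n$-th configuration is defined and continuous in $a$, and $g_{n+1}(0)$ sweeps $[-q_n,0]$.

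\partn{1}
Fix $p_0$ and $q_0=p_0/200$ with $J_0=[-p_0,p_0]$ in the chart.
For $a=a_*$ the critical values are repelling fixed points, so all cycles are repelling.
Each interval of monotonicity of $f^k$ is mapped onto $I_a$, and these intervals shrink as $k\to+\infty$.
So some iterate maps an interval $\hd_0\subset(0,q_0)$ diffeomorphically onto $J_0^*$.
This persists on a window $[a_0,a_*]$ and defines $u_0$.

Take $a_0$ so close to $a_*$ that $f([-\beta(a),-1])\supset J_0$ on this window.
Let $V_M$ be the $M$-th preimage of $J_0$ under $f|_{[-\beta(a),-1]}$.
These intervals converge to $-\beta(a)$, uniformly in $a$.
For large $M$, the point $f(c)$ is thus to the right of $V_M$ at $a_0$ and to its left at $a_*$, so it sweeps $V_M$ on a window in $(0,a_*)$.
There $f^{M+1}$ defines a branch $g_1$ of parity $1$ that is folding onto $J_0$, and $g_1(0)$ sweeps $J_0$.
If $M$ is large, then $D(g_1)$ is disjoint from $\hd_0$ and (i) holds.
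We pass to a window on which $g_1(0)$ sweeps $[-q_0,0]$.
By compactness there is $\Lambda_0$ such that~\eqref{e:size} holds on it.

\partn{2}
Suppose that the configuration of level $n-1$ has been constructed, with size at most $\Lambda_{n-1}$.
We use the notation of~\S\ref{ss:comb} with $T=T_n$.
On a smaller window $g(0)$ sweeps $-\hd^{(T)}$, so (R1) holds and $u(0)$ sweeps $J^-$.

By part~1 of Proposition~\ref{p:bounds} and Lemma~\ref{l:entry}, for each $a$ in this window $\Leb\{\tau_n>K\}$ decreases to $0$ as $K\to+\infty$.
The condition $\tau_n(z)\le K$ is open in $(z,a)$, so this measure is upper semicontinuous in $a$.
By Dini's theorem the convergence is uniform.
Hence (ii) holds at level $n$, on the whole window, for every sufficiently large $S_n$.

On a smaller window $u(0)$ sweeps $-\hd^-$, so (R2) holds and $h(0)$ sweeps $J^-$.
On a smaller one still, $h(0)$ sweeps $[0,\max B_0]$.
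If $h(0)$ sweeps $[0,\max B_j]$ on a window, then it sweeps $[0,\min B_j]$ on a smaller one.
There $B_{j+1}$ is defined, and on a yet smaller window $h(0)$ sweeps $[0,\max B_{j+1}]$.
By induction, there is a window on which $h(0)$ sweeps $B_{S_n-1}$.
On it $g^+(0)$ sweeps $J$, and we restrict once more so that it sweeps $[-q,0]$.
Now (R3) holds, and by Proposition~\ref{p:bounds} the new configuration has size at most $\Lambda_n$.

\partn{3}
The nested windows have a common point.
At each level there are infinitely many choices of $S_n$, and different choices give disjoint windows.
So we obtain uncountably many parameters.
\end{proof}

\section{Geometry of a renormalization}\label{s:bounds}

In this section we prove Proposition~\ref{p:bounds}, keeping its notation.
Note that $\max U^-\ge6q^-\ge6p$, and that $q^-\le\exp(\Lambda/4)\,p$.

\subsection{The trap}

Assume (R1), and put $\omega=-g(0)-p>0$.
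The map $g^T$ sends $[p,p+\omega]$ onto an interval $[p,y]$ with $y\in\hd^-$.
Along the way the points stay in $[p,q^-]$, where $g(x)\ge x$, so $g'\ge\ell/2$ by~\eqref{e:der}.
Hence
$$ \omega\le q^-(\ell/2)^{-T}\le p\,(\ell/2)^{-\ell}. $$
By~\eqref{e:value} we have $\omega/(6p)\le(q/p)^\ell\le\omega/p$, and so $q\le2p/\ell$.

By~\eqref{e:der} we have $g'(p)\le6\ell$, and $g'\le36\ell$ on the part of $[0,p+p/\ell]$ that is mapped into $U^-$.
Since $\max U^-\ge6p$, this part contains $[0,p+p/(36\ell)]$.
Thus
\begin{equation}\label{e:gprime}
g'\le36\ell\quad\text{on }[0,p+p/(36\ell)]\subset D(g).
\end{equation}
As $y\notin D(g)$, it follows that $\omega\,(36\ell)^T\ge p/(36\ell)$.
Therefore $\log(p/q)\le C(T/\ell)L$, which proves part~1 of Proposition~\ref{p:bounds}.

\subsection{The two passages through $d^-$}

For the rest of the section assume (R1)--(R3).
Put $\Phi=-g^{T+1}$.
This map is increasing on $[0,q]$, and sends it onto $[-y,-p]$.
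Define points $0<v<v'<v''<q$ by
$$ h(v)=p,\qquad h(v')=\max U^-,\qquad u(v'')=\max U^- . $$

\begin{lemm}\label{l:passages}
\begin{enumerate}
\item[1.] The points $\Phi(0)$ and $u(0)$ lie in $-d^-$, at distance at least $|d^-|/5$ from its end points.
Both $\Phi(v'')$ and $u(v')$ are the right end point of $-d^-$.
\item[2.] On $[0,q]$ we have $\Phi(x)=H(x^\ell)$, where $H$ has distortion at most $C(q^-/p)^2$.
\item[3.] We have $m([v,q])\le C(\Lambda+1)$.
\end{enumerate}
\end{lemm}

\begin{proof}
\partn{1}
The branch $u^-$ maps $-d^-$ onto $U^-$ with distortion at most $2$.
It sends $\Phi(0)$ and $u(0)$ to $\pm u(0)$ and $\pm h(0)$, which belong to $[-q^-,q^-]$.
Since $q^-\le\frac16\max U^-$, the first assertion follows.
The second follows from the definitions of $v'$ and $v''$.

\partn{2}
The inverse of $g^T\colon[p,p+\omega]\to[p,y]$ extends to $(0,p^-)$, and $[p,y]$ is $(p/q^-)$-well inside this interval.
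The assertion follows from the Koebe principle and the proof of Lemma~\ref{l:fold}.

\partn{3}
By parts~1 and~2 and by~\eqref{e:value},
$$ \Bigl(\frac q{v''}\Bigr)^\ell\le C\Bigl(\frac{q^-}p\Bigr)^2\frac{p^-}{|d^-|},\qquad
\Bigl(\frac{v''}{v'}\Bigr)^\ell\le C\frac{p^-}{|d^-|},\qquad
\Bigl(\frac{v'}v\Bigr)^\ell\le C\frac{p^-}p . $$
Since $q^-\ge|d^-|$, by~\eqref{e:size} each right-hand side is at most $C\exp(2\Lambda)$.
\end{proof}

\subsection{The saddle-node cascade}

For $0\le j\le S$ put $x_j=h^j(0)$.
For $j\ge1$ we have $x_j\in B_{S-j}$, so
$$ 0=x_0<p^+<x_1<\dots<x_{S-1}\le v<q\le x_S\le p . $$
Here $p^+<x_1$ because $h(p^+)\in B_{S-1}$ lies to the left of $h(x_1)\in B_{S-2}$.
Since $h$ is increasing, it also follows that $h(x)>x$ on $[0,v]$.

\begin{lemm}\label{l:cascade}
\begin{enumerate}
\item[1.] We have $p/(C\ell)\le p-x_S\le2p/\ell$, and $g$ has distortion at most $C$ on $[x_S,p]$.
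\item[2.] We have $m([x_{S-2},x_{S-1}])\ge L-3$.
\item[3.] We have $m([p^+,v])\le C\log(\ell p/v)+\log(q/p^+)$.
\end{enumerate}
\end{lemm}

\begin{proof}
\partn{1}
We have $g(x_S)=\pm g^+(0)\in G$.
So~\eqref{e:value} gives $(x_S/p)^\ell\ge1/7$, which implies the upper bound and, by~\eqref{e:der}, the distortion bound.
The lower bound follows from~\eqref{e:gprime}.

\partn{2}
By~\eqref{e:value},
$$ \Bigl(\frac{x_{S-1}}{x_{S-2}}\Bigr)^\ell\ge\frac12\,\frac{x_S-x_1}{x_{S-1}-x_1}\ge\frac p{4q}\ge\frac\ell8 . $$

\partn{3}
Put $R=\ell p/v$.
By~\eqref{e:der} we have $h'\le4R$ on $[0,v]$.
By part~2, the point $x=x_1(1+1/\ell)$ is at most $v$.
Hence $x_1/\ell<h(x)-h(0)\le6(x_2-x_1)$, and
$$ \Bigl(\frac v{x_1}\Bigr)^\ell\le2\,\frac{p-x_1}{x_2-x_1}\le12R\,\frac v{x_1}. $$
It follows that $v/x_1\le R$, and so $x_2-x_1\ge pR^{-C}$.

The map $h^{S-2}$ sends $[x_1,x_2]$ onto $[x_{S-1},x_S]$, and its inverse extends to $(x_{S-2},p)$.
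We have $x_{S-1}-x_{S-2}\ge(x_S-x_{S-1})/(4R)$ and $p-x_S\ge p/(C\ell)$.
By the Koebe principle the distortion of $h^{S-2}$ on $[x_1,x_2]$ is at most $R^C$.
Therefore its derivative there is at most $R^C$ as well.

Let $v^+>p^+$ be such that $g^+(v^+)=q$.
The interval $[x_1,h(v^+)]$ is contained in $B_{S-1}\cap[x_1,x_2]$.
It is mapped by $g\circ h\circ h^{S-2}$, whose derivative on it is at most $R^C$ in absolute value, onto an interval of length at least $q$.
Since $q\ge v\ge p/R$, we get $h(v^+)-h(0)\ge pR^{-C}$.
Applying~\eqref{e:value} to $h$ and to $g^+$, we obtain
$$ (v/v^+)^\ell\le R^C\qquad\text{and}\qquad(v^+/p^+)^\ell\le4q/p^+ . \qedhere$$
\end{proof}

\begin{proof}[Proof of part 2 of Proposition~\ref{p:bounds}]
Put $Y=m([p^+,q])$.
Then $\log(q/v)\le\log(q/p^+)=Y/\ell$.
Lemmas~\ref{l:passages} and~\ref{l:cascade} give
$$ Y\le C\bigl(\Lambda+L+\log(p/q)\bigr)+CY/\ell . $$
Together with part~1 of the proposition this yields $Y\le C(\Lambda+L)$.

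For $w\in U$ we have $w-u(0)\le2q^-$.
So~\eqref{e:log} gives $m(d)\ge p/(Cq^-)\ge\exp(-\Lambda/4)/C$.
Since $|d|\ge m(d)\,p^+/\ell$,
$$ \log\frac p{|d|}\le C+\frac\Lambda4+L+\log\frac pq+\frac Y\ell\le CL+\Bigl(\frac14+\frac{CL}\ell\Bigr)\Lambda . $$
For a suitable $C_0$ and large $\ell$, this is at most $C_0L+\Lambda/2$, and $Y/\ell$ is at most a quarter of $C_0L+\Lambda/2$.
\end{proof}

\section{The invariant measures}\label{s:measures}

From now on $f$ satisfies the hypotheses of Theorem~A.
We index by $n$ the objects $J_n$, $G_n$, $U_n$, $d_n$, $h_n$ of level $n$.
The intervals $J_n$ shrink to $c$.
By Lemma~\ref{l:entry} there is thus no non-repelling cycle, and in particular $c$ is not periodic.

Let $\varphi$ be one of the branches $g_n$, $u_n$, $h_n$, with the convention $D(u_0)=\hd_0\cup(-\hd_0)$.
A \emph{positive $\varphi$-block} is an orbit segment of length $t(\varphi)$ starting in $D(\varphi)$.
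A \emph{negative} one starts in $D(\varphi)^*$.

For $n\ge1$, the interval $D(\varphi)$ contains $c$ and is mapped into $J_{n-1}\cup J_{n-1}^*$ by $f^{t(\varphi)}$.
By the absence of wandering intervals,
\begin{equation}\label{e:shadow}
\max\bigl\{|f^j(D(\varphi))|\bigm|\varphi\in\{g_n,u_n,h_n\},\ 0\le j\le t(\varphi)\bigr\}\longrightarrow0\quad\text{as }n\to+\infty .
\end{equation}
So positive blocks shadow the orbit of $c$, and negative blocks shadow that of $-c$.

By (R1)--(R3), a $u_n$-block and a $g_{n+1}$-block are concatenations of the respective forms
\begin{equation}\label{e:words}
g_n^{T_n+1}\,u_{n-1}\qquad\text{and}\qquad\bigl(g_n^{T_n+1}\,u_{n-1}\,u_{n-1}\bigr)^{S_n}\,g_n ,
\end{equation}
read from left to right.
In both cases all the $g_n$-blocks have the same sign as the whole block, and consecutive $u_{n-1}$-blocks have opposite signs.
Put $\gamma_n=t(u_{n-1})/t(g_n)$.
Then $\gamma_1\le1/32$ and $\gamma_{n+1}\le1/S_n$, so $\sum_n\gamma_n\le1/16$.

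Denote by $\nu_n$ the empirical measure of the first $t(g_n)$ points of the orbit of $c$.
Let $\chi(z)$ be the sign of $z\in I_a$.

\begin{prop}\label{p:measures}
The set $X=\omega(c)$ is a minimal Cantor set containing both critical points, and $X^*=X$.
The measures $\nu_n$ converge to a measure $\mu_+$ with $\int\chi\,d\mu_+\ne0$.
The invariant probability measures on $X$ are the convex combinations of $\mu_+$ and $\mu_-=\mu_+^*$.
\end{prop}

\begin{proof}
\partn{1}
The orbit of $c$ begins with a positive $g_N$-block for every $N$.
By~\eqref{e:words}, for every $n$ each of its initial segments is covered by consecutive $g_n$-blocks and $u_{n-1}$-blocks, with never three $u_{n-1}$-blocks in a row.
Each $g_{n+2}$-block contains $u_n$-blocks of both signs, and hence $g_n$-blocks of both signs.
So the orbit of $c$ visits each of $D(g_n)$ and $D(g_n)^*$ with bounded gaps.
It follows that $X$ is minimal and contains $c$ and $-c$, so $X^*=X$.
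As $c$ is not periodic, $X$ is an infinite minimal set of an interval map, and is therefore a Cantor set.
It does not contain the fixed point $z=0$, so $\chi$ is continuous near $X$.

\partn{2}
For $j<t(g_n)$, the interval $f^j(D(g_n))$ does not contain the fixed point $z=0$.
So $\chi$ has the same average $s_n=\int\chi\,d\nu_n$ on all positive $g_n$-blocks.
In~\eqref{e:words}, the $u_{n-1}$-blocks take up a proportion at most $\gamma_n$ of a $g_{n+1}$-block.
Hence $|s_{n+1}-s_n|\le2\gamma_n$.
By (i) we have $s_1\le-15/16$, so $s_n$ converges to a number $s<0$.

\partn{3}
Let $\mu_+$ be an accumulation point of $(\nu_n)$.
It is invariant, it is supported on $X$, and $\int\chi\,d\mu_+=s$.
The integral of $\chi$ with respect to $\mu_-=\mu_+^*$ is $-s$, so $\mu_-\ne\mu_+$.

Every ergodic measure $\mu$ on $X$ is a limit of empirical measures of longer and longer segments of the orbit of $c$.
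Up to end effects, such a segment consists of $g_n$-blocks, except for a proportion at most $2\gamma_n$.
By~\eqref{e:shadow}, the distance from $\mu$ to the segment joining $\nu_n$ and $\nu_n^*$ thus tends to $0$ with $n$.
So $\mu$, and hence every invariant measure on $X$, lies between $\mu_+$ and $\mu_-$.
A measure in this segment is determined by the integral of $\chi$, so $\mu_+$ is the only accumulation point of $(\nu_n)$.
\end{proof}

\section{Typical orbits}\label{s:typical}

We have $\Lambda_n\to2C_0L$.
So Proposition~\ref{p:bounds}, together with the inequality $|d_n|\ge m(d_n)\,p_{n+1}/\ell$, shows that for all large $n$
\begin{equation}\label{e:stable}
\ell^{-C}\le\frac{q_n}{p_n}\le\frac2\ell,\qquad m([p_{n+1},q_n])\le CL,\qquad p_{n+1}\ge\frac{q_n}2,\qquad|d_n|\ge\frac{q_n}{C\ell}.
\end{equation}
In particular, on $[p_{n+1},q_n]$ the measure $m$ agrees with $(\ell/q_n)\Leb$ up to a factor $2$.

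\subsection{The escaping set}

Fix $\eta>0$.
Choose $n_0$ so that~\eqref{e:stable} holds for $n\ge n_0$, so that the maximum in~\eqref{e:shadow} is less than $\eta$ for $n\ge n_0$, and so that $J_{n_0-1}$ lies within distance $\eta$ of $c$.
The purpose of this subsection is to prove the following.

\begin{prop}\label{p:escape}
For $n\ge n_0$, the points of $G_n$ whose orbit leaves the $\eta$-neighborhood of $X$ form a subset of relative measure at most $4^{n_0-n}$.
\end{prop}

Fix $N>n_0$.
Let $E$ be the set of points whose orbit leaves the $\eta$-neighborhood of $X$ before entering $J_N\cup J_N^*$.
The set $E\cap J_{n_0-1}$ is symmetric in the chart.
For $n\ge n_0$, the blocks of $g_n$, $u_n$ and $h_n$ stay in the $\eta$-neighborhood of $X$.
So each of these branches maps the part of $E$ in its domain into $E$.
We use these two facts without further mention.

For $n\ge n_0$ put
$$ \eps_n=\frac{|E\cap G_n|}{|G_n|},\qquad r_n=m\bigl(E\cap[p_{n+1},q_n]\bigr). $$
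Both numbers vanish for $n\ge N$.
Let $y_n$ be the zero of $u_n$ in $d_n$, and put
$$ \rho_n=\max_{y\in\{p_{n+1},\,y_n\}}\int_{E\cap U_n}\frac{dw}{q_n/\ell+|w-y|}. $$
The two points in this maximum are those near which the critical orbit passes at the next level.
In the proofs below we drop the index $n$, and use the superscripts $-$ and $+$ for the levels $n-1$ and $n+1$.

\begin{lemm}\label{l:trap}
Let $n\ge n_0$. Then
\begin{equation}\label{e:eps}
\eps_n\le2\eps_{n+1}+r_n/\ell .
\end{equation}
Moreover, for each $y$ that belongs to $G_n$ or lies outside $\Int J_n$,
\begin{equation}\label{e:trap}
\int_{E\cap(J_n\setminus G_n)}\frac{dw}{q_n/\ell+|w-y|}\le CL\eps_n,
\qquad\text{and}\qquad
\int_{E\cap J_n}\frac{dw}{q_n+|w|}\le CL\eps_n .
\end{equation}
\end{lemm}

\begin{proof}
By the proof of Lemma~\ref{l:entry}, up to a null set $J\setminus G$ is a disjoint union of intervals $W$, each mapped by an iterate of $g$ diffeomorphically onto $G$.
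This iterate extends to a diffeomorphism from an interval $\widehat W\subset\pm[q,p]$ onto $J$.
By the Koebe principle, $|E\cap W|\le2\eps_n|W|$, and $W$ is $1$-well inside $\widehat W$.

In particular $|E\cap J|\le2\eps_n|J|$.
The same inequality at level $n+1$, together with $|E\cap[p^+,q]|\le qr_n/\ell$, gives~\eqref{e:eps}.

The point $y$ is not in the interior of $\widehat W$, so the first integrand in~\eqref{e:trap} varies by a factor at most $2$ on $W$.
The first integral is thus at most $4\eps_n$ times the integral of the same function over $J$, and the latter is at most $CL$ by~\eqref{e:stable}.
For the second integral take $y=0$, and note that $G$ contributes at most $2\eps_n$.
\end{proof}

The next lemma shows that most of $E$ stays away from $p_{n+1}$ and $y_n$.
It is the source of the contraction.

\begin{lemm}\label{l:rho}
For $n\ge n_0+1$ we have $\rho_n\le Cr_n/L+C\ell^{1/2}(\eps_{n-1}+\eps_n+\eps_{n+1})$.
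\end{lemm}

\begin{proof}
Let $y$ be $p^+$ or $y_n$, and let $A$ be the set of $x\in[p^+,q]$ with $\ell\,|\log(x/y)|\le L/4$.
By~\eqref{e:trap}, the set $U\setminus G$ contributes at most $CL\eps_n$ to the integral, and $J^+$ contributes at most $CL\eps_{n+1}$.
On $G\setminus(J^+\cup A)$ we have $|w-y|\ge Lq/(C\ell)$, so this set contributes at most $Cr_n/L$.
The contribution of $A$ is at most $m(E\cap A)$, which we now estimate.

\partn{1}
Suppose $y=p^+$.
We have $g^+(y)-g^+(0)\le2q$ and $p\ge\ell q/2$.
By~\eqref{e:value}, the point at which $g^+$ reaches $\max U$ is at $m$-distance at least $L-C$ from $y$.
So $g^+(A)\subset[p^+,\max U]$.
By~\eqref{e:log} and~\eqref{e:trap},
$$ m(E\cap A)\le2\int_{E\cap[p^+,\max U]}\frac{dw}{w-g^+(0)}\le CL\eps_n . $$

\partn{2}
Suppose $y=y_n$.
Then $u(y)-u(0)=|u(0)|$ lies between $p\ge q^-/2$ and $q^-\le2p^-/\ell$.
As in part~1, it follows that $u(A)\subset U^-$.
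By~\eqref{e:value}, for $w\in u(A)$ we have $w-u(0)\ge\ell^{-1/4}q^-/4$, and hence $w-u(0)\ge\ell^{-1/4}(q^-+|w|)/C$.
So~\eqref{e:log} and~\eqref{e:trap} give $m(E\cap A)\le C\ell^{1/4}L\,\eps_{n-1}$.
\end{proof}

\begin{lemm}\label{l:layer}
For $n\ge n_0+1$ we have $r_n\le C\rho_{n-1}+CL^2(\eps_{n-1}+\eps_n)$.
\end{lemm}

\begin{proof}
We use the notation of~\S\ref{s:bounds}, and split $[p^+,q]$ at the points $x_1$ and $x_{S-1}$.

\partn{1}
We first estimate $\kappa=m(E\cap[x_{S-1},q])$.
By Lemma~\ref{l:passages} and~\eqref{e:stable}, the estimate~\eqref{e:log} holds for $\Phi$ on $[0,q]$, with an absolute constant.
The sets $\Phi([v'',q])$ and $u([v',v''])$ lie in $U^-$, to the right of $-d^-$.
For $w$ in either of them, the same lemma and~\eqref{e:stable} show that both $w-\Phi(0)$ and $w-u(0)$ are at least $(q^-/\ell+|w+y_{n-1}|)/C$.
Hence $m(E\cap[v',q])\le C\rho_{n-1}$.

Next, $h$ maps $[x_{S-1},v']$ onto $[x_S,\max U^-]$, where $w-h(0)\ge(q^-+w)/C$.
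By~\eqref{e:log} and~\eqref{e:trap} we conclude that
\begin{equation}\label{e:kappa}
\kappa\le C\rho_{n-1}+CL\eps_{n-1}.
\end{equation}

\partn{2}
Let $\mathcal H$ be the hyperbolic measure of $E\cap[x_{S-1},x_S]$ in $(x_{S-2},p)$.
By Lemma~\ref{l:cascade} we have $x_{S-1}-x_{S-2}\ge Lq/(C\ell)$ and $p-x_S\ge p/(C\ell)$.
So $[x_{S-1},q]$ contributes at most $C\kappa/L$ to $\mathcal H$.
Applying~\eqref{e:trap} with $y=x_{S-2}$ and with $y=p$ to the remaining part, we get
$$ \mathcal H\le C\kappa/L+CL\eps_n . $$

For $1\le j\le S-2$, the map $h^{S-1-j}$ sends $[x_j,x_{j+1}]$ onto $[x_{S-1},x_S]$.
It extends to a diffeomorphism from an interval $(x_{j-1},b_j)$ onto $(x_{S-2},p)$, where $b_j\le\min\{x_{j+2},v\}$.
By the Koebe principle,
$$ |E\cap[x_j,x_{j+1}]|\le(b_j-x_j)\int_{E\cap[x_j,x_{j+1}]}\frac{dx}{b_j-x}\le2(b_j-x_j)\,\mathcal H . $$
By~\eqref{e:stable} we have $\sum_j(b_j-x_j)\le2(v-x_1)\le CLq/\ell$.
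Therefore
\begin{equation}\label{e:middle}
m(E\cap[x_1,x_{S-1}])\le CL\,\mathcal H\le C\kappa+CL^2\eps_n .
\end{equation}

\partn{3}
It remains to consider $A=E\cap[p^+,x_1]$.
Put $A'=h^{S-1}(A)\subset E\cap[x_{S-1},x_S]$.
We apply~\eqref{e:log} to $h$, and then the Koebe principle to the diffeomorphism $h^{S-2}\colon(x_1,b_1)\to(x_{S-1},p)$.
This gives
$$ m(A)\le2\int_{h(A)}\frac{dw}{w-x_1}\le4\int_{A'}\frac{dw}{w-x_{S-1}}+4\mathcal H . $$
The part of the last integral with $w\ge x_{S-1}\exp(1/\ell)$ is at most $C\kappa+CL\eps_n$, by~\eqref{e:trap} with $y=x_{S-1}$.

By Lemma~\ref{l:fold}, the map $h$ sends $[x_{S-1},x_{S-1}\exp(1/\ell)]$ into $[x_S,7p]\subset U^-$, with distortion at most $C$.
So the remaining part is at most
$$ C\int_{A''}\frac{dw}{w-x_S},\qquad\text{where }A''=h^S(A)\cap[x_S,7p]\subset E . $$
Here $h^S(A)$ is taken over the points at which $h^S$ is defined.
For $w\ge p$ we have $w-x_S\ge(q^-/\ell+w-p)/C$, so $A''\cap[p,7p]$ contributes at most $C\rho_{n-1}$.

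Finally, $g$ has distortion at most $C$ on $[x_S,p]$.
Each point of $A''\cap[x_S,p]$ is of the form $h^S(x)$ with $x\in D(g^+)$ and $x\ge p^+$.
Its image under $g$ is thus a point of $E\cap J$ whose distance to $g(x_S)\in G$ is $g^+(x)-g^+(0)\ge q/2$.
By the second inequality in~\eqref{e:trap}, these points contribute at most $CL\eps_n$.
Altogether
$$ m(A)\le C\kappa+C\rho_{n-1}+CL\eps_n . $$
The lemma follows from this, \eqref{e:kappa} and~\eqref{e:middle}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:escape}]
Put $M=\max_{n\ge n_0}4^{n-n_0}r_n$.
Iterating~\eqref{e:eps}, we obtain
\begin{equation}\label{e:epsM}
\eps_n\le\frac1\ell\sum_{j\ge0}2^jr_{n+j}\le\frac{2M}\ell\,4^{n_0-n}.
\end{equation}
For $n\ge n_0+2$, Lemmas~\ref{l:rho} and~\ref{l:layer} give
$$ r_n\le\frac CL\,r_{n-1}+C\ell^{1/2}(\eps_{n-2}+\eps_{n-1}+\eps_n). $$
Hence $4^{n-n_0}r_n\le C(L^{-1}+\ell^{-1/2})M\le M/2$.
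So either $M=0$, or the maximum is attained at $n_0$ or at $n_0+1$.
In both cases $M\le CL$ by~\eqref{e:stable}, and~\eqref{e:epsM} gives $\eps_n\le4^{n_0-n}$.

This bound does not depend on $N$.
As $N\to+\infty$ the sets $E$ increase.
Their union contains every point whose orbit leaves the $\eta$-neighborhood of $X$, except possibly for preimages of the critical points, which form a countable set.
\end{proof}

\subsection{Proof of Theorem A}

Properties 1 and 2 are given by Proposition~\ref{p:measures}, so we only need to prove property~3.

By (ii) and the Borel--Cantelli lemma, almost every $z\in I_a$ satisfies $\tau_n(z)\le S_n/n$ for all large $n$.
For such $z$ and $n$, let $W_n(z)\ni z$ be the interval that $f^{\tau_n(z)}$ or $-f^{\tau_n(z)}$ maps diffeomorphically onto $G_n$.
This diffeomorphism extends onto $U_n$, so its distortion is at most $C$.
By the absence of wandering intervals, $|W_n(z)|\to0$.

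\partn{1}
Given $\eta>0$, let $Z$ be the set of points $z$ with $\limsup_k\dist(f^k(z),X)>\eta$.
It is invariant by $f$ and by $z\mapsto-z$.
Suppose that it has positive measure, and let $z$ be a density point of $Z$ as above.
The density of $Z$ in $W_n(z)$ tends to $1$, and therefore so does its density in $G_n$.
This contradicts Proposition~\ref{p:escape}.
As $\eta$ is arbitrary and $X$ is minimal, $\omega(z)=X$ for almost every $z$.

\partn{2}
We now show that $\mu_+$ is an accumulation point of the empirical measures of almost every point.
Suppose not.
Then there are a neighborhood $\mathcal V$ of $\mu_+$, an integer $k_0$, and a set $Z$ of positive measure whose points have no empirical measure of length $k\ge k_0$ in $\mathcal V$.
Let $z$ be a density point of $Z$ as above, and let $n$ be large.

By~\eqref{e:stable} and~\eqref{e:log}, both $J_{n+1}$ and the part of $d_n$ that $u_n$ maps onto $J_{n+1}$ have length at least $\ell^{-C}|G_n|$.
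If $f^{\tau_n(z)}$ maps $W_n(z)$ onto $G_n$, let $W'\subset W_n(z)$ correspond to the first of these two intervals.
If it maps $W_n(z)$ onto $G_n^*$, let $W'$ correspond to the second.
In both cases $|W'|\ge\ell^{-C}|W_n(z)|$.
Since $u_n$ has parity $-1$, in both cases each point of $W'$ starts a positive $g_{n+1}$-block at a time not exceeding
$$ \frac{S_n}n+t(u_n)\le\Bigl(\frac1n+\frac1{S_n}\Bigr)\,t(g_{n+1}). $$
By~\eqref{e:shadow} and the convergence $\nu_{n+1}\to\mu_+$, the empirical measure of such a point at the end of this block belongs to $\mathcal V$.
So $W'$ is disjoint from $Z$ for all large $n$, which contradicts the choice of $z$.

\partn{3}
By symmetry, $\mu_-$ is also an accumulation point of the empirical measures of almost every point.
The set of accumulation points is connected, and by part~1 it consists of invariant measures supported on $X$.
By Proposition~\ref{p:measures} it is the whole segment joining $\mu_+$ and $\mu_-$.
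This completes the proof of Theorem~A.
\qed

\end{document}
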